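# An Exponential Sample Lower Bound for Multi-Pass Streaming SVMs

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the bias-regularized SVM in a streaming setting that favors the algorithm: the examples are independent, they are linearly separable, and they may be read many times. Stochastic gradient descent (SGD) solves the problem with $O(d)$ words of memory, but it uses polynomially many examples in $1/\lambda$, where $\lambda$ is the regularization parameter. A learner that stores $O(d)$ examples finds an accurate classifier for every $\lambda$.

We show that moderate amounts of extra memory and extra passes cannot close this gap. There is a constant $c>0$ such that, for $\lambda=2^{-d}$, an algorithm that makes $d^c$ passes and has room for $d^c$ examples needs $2^{d^c}$ examples to predict labels with advantage $2^{-d^c}$. The bound is unconditional and allows arbitrary predictors. It also holds for interactive protocols on a tree of exponentially many machines. The proof is a simulation theorem: after a random linear encoding of the data, such a protocol learns no more than it could from a small number of unencoded examples.

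## 1 Introduction

For a distribution $\mathcal D$ of examples $(x,y)\in\mathbb R^d\times\{-1,+1\}$ with $\|x\|\le1$, the bias-regularized SVM objective is

$$F_\lambda(\theta,b)=\frac\lambda2\|(\theta,b)\|^2+\mathbb E\max\{0,1-y(\theta^Tx+b)\}.$$

Andoni, Burns, Li, Mahabadi and Woodruff [1] asked whether a streaming algorithm can minimize this objective at less than the $1/(\lambda\varepsilon)$ cost of SGD [2]. They studied arbitrary streams, and noted that a long enough stream of independent examples can be handled in $O(d)$ words.

Here "long enough" means about $1/\lambda$, which is exponential in the precision of the data. With more memory, this cost disappears from the classification task: on separable data, storing $O(d)$ examples and solving a linear program gives error $1\%$. Practical solvers lie in between. They keep a few vectors and run for several epochs. Can any algorithm of this kind learn from $\mathrm{poly}(d,\log(1/\lambda))$ examples? We prove that none can.

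### 1.1 Our Results

Throughout, $\lambda=2^{-w}$ and the coordinates of $x$ are multiples of $2^{-w}$, so an example occupies about $dw$ bits. The advantage of a predictor $h:\mathbb R^d\to[-1,1]$ is $\mathrm{adv}(h)=\mathbb E_{\mathcal D}[y\,h(x)]$.

**Multi-pass streaming.** An algorithm keeps a bounded state between examples and sees the same examples in every pass. Its updates may be arbitrary measurable functions, and it has free access to random coins. Its output is a function of the coins and the final state.

**Theorem 1.1.** *There are absolute constants $c>0$ and $N_0$ with the following property. Let $d,w,N$ be integers with $N_0\le N\le\min\{d,\,w/\log d\}^c$. There is a random distribution $\mathcal D$ such that:*

1. *There is always a $\theta^*$ with $\|\theta^*\|\le\lambda^{-1/4}$ and $y\,\theta^{*T}x\ge1$ on the support of $\mathcal D$. Hence $\min F_\lambda\le\sqrt\lambda$.*
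2. *Every algorithm that makes $N$ passes over at most $2^N$ independent examples, using $Ndw$ bits of memory, outputs a predictor with $|\mathrm{adv}(h)|\le2^{-N}$, except with probability $2^{-N}$.*

*In particular, if the algorithm outputs $(\hat\theta,\hat b)$, then $F_\lambda(\hat\theta,\hat b)\ge1-2^{-N}$ except with probability $2^{-N}$.*

Since $F_\lambda(0,0)=1$, the algorithm does essentially no better than ignoring the data. The predictor need not be linear, so kernels and other loss functions do not help. Taking $w=d$ and decreasing $c$ gives the statement in the abstract. The sample bound is already superpolynomial when $w$ is a large enough power of $\log d$.

**Distributed protocols.** A *tree protocol* runs on a complete binary tree of depth $N$. Each leaf holds one independent example, and each node has unlimited memory and computation. In an *exchange*, a parent sends a message to a child, and the child replies after any exchanges with its own children. The root outputs the predictor.

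**Theorem 1.2.** *Part 2 of Theorem 1.1 holds for every tree protocol in which each edge carries at most $N$ exchanges and each message has at most $Ndw$ bits.*

This model includes forward and backward passes, mergeable summaries, and combinations of these.

**Random-order streams.** The bound also applies to the objective of [1], which averages over the stream itself.

**Corollary 1.3.** *Let $64Ndw\le n\le2^N$. There is a distribution over data sets of size $n$, each with optimum at most $\sqrt\lambda$, with the following property. Every $N$-pass algorithm with $Ndw$ bits of memory that reads the data in random order returns a solution of value at least $1/2$, except with probability $2^{1-N}$.*

### 1.2 Related Work

**Streaming linear prediction.** The lower bounds for SVMs in [1], and the tight point-estimation bounds of Li, Lin and Woodruff [3], concern arbitrary streams. Dagan, Kur and Shamir [4] showed that separating $\Theta(d)$ points in one pass takes $\Omega(d^2)$ bits. They asked about the distributional setting, and remarked that no exponential gap was known over the reals. We borrow their way of turning a null-vector problem into a classification problem.

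For one-pass Gaussian regression with $d^2/4$ bits, Sharan, Sidford and Valiant [5] proved that $\Omega(d\log\log(1/\varepsilon))$ samples are needed. They also asked what happens when examples can be reread. A recent preprint [6] obtains $\Omega(d\log(1/\varepsilon))$ for one pass. These bounds allow more memory than ours, but they are polynomial in the size of an example. We know of no earlier superpolynomial sample bound for real linear prediction against algorithms that can store several examples and make a second pass.

**Exponential memory–sample bounds.** Raz [7] proved such a bound for learning parities. It was extended to two passes by Garg, Raz and Tal [8], and to a constant number of passes by Lyu, Tal, Wu and Yang [9]. These arguments apply to problems that are hard for statistical queries. Halfspaces are efficiently learnable with statistical queries [10], so a different source of hardness is needed.

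**Oracle models.** Memory–query tradeoffs for convex problems began with Marsden et al. [11]. Blanchard [12] obtained bounds polynomial in the inverse accuracy for feasibility problems, and Yu and Blanchard [13] obtained exponential tradeoffs at high accuracy. Our use of layers at separated scales is in the spirit of [12]. In those works, the queries reveal which vectors the algorithm knows, and the oracle chooses what to disclose. Here every example exposes all layers, and the algorithm can return to it later.

### 1.3 Techniques

**Linear encryption.** A *layer* maps a vector $z$ to $(g,Ag+\rho z)$. The vector $g$ is fresh Gaussian noise, $A$ is a fixed random key, and $\rho$ is tiny. Decryption is linear, so a composition of layers preserves linear separability. The key is too large to store, although an algorithm can hold a few decrypting vectors. The layer is a real analogue of Raz's bounded-storage cipher [7], but a single layer can be broken in polynomial time. We therefore use many layers.

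**Simulating a subtree.** We show by induction that a subtree of height $j$ can be imitated by an agent that knows the outer $4j$ keys. The agent uses $N^{O(1)}$ samples of what lies beneath them, and $N^{O(1)}$ noisy products with the covariance matrix. Joining two subtrees doubles both counts. Four more layers then restore them. This recursion resembles the analysis of Nisan's generator [14].

**Restoring the counts.** A covariance query gets through a layer only if it is almost a decrypting vector. Few independent queries can have this property (Section 3).

Reducing the number of samples is the main step (Section 4). We prove a lifting theorem for interactive protocols on Gaussian matrices. It uses a continuous version of the density-restoring partitions of Göös, Pitassi and Watson [15]. It also uses the smoothness of random projections, as in Peres and Schlag [16]. The other party knows the keys and can steer the protocol to rare transcripts. For that reason, each error is controlled relative to the weight of its own transcript. This is what permits many passes.

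**Open problems.** Our exponent $c$ is small, and we have not optimized it. We do not know whether the theorem extends to memory for $d^{1-o(1)}$ examples. The theorem also says nothing when $1/\lambda$ is polynomial in $d$, which is the regime of the conjecture in [5].

## 2 The Hard Instance

**Parameters.** Set

$$K=\lfloor d/4N\rfloor,\quad \beta=\lfloor w/12N\rfloor,\quad \rho=2^{-\beta},\quad \Lambda=(2^NK\beta)^{10},\quad\eta=1/\Lambda,\quad S=N^4K\beta .$$

Then $S\ge Ndw$. Matrix norms are Frobenius norms unless marked otherwise, and $\Pi_U$ is the orthogonal projection onto $U$.

We write $a\lesssim b$ if $a\le\Upsilon b$ for a *slack factor* $\Upsil=\rho^{-N^{O(1)}}\Lambda^{KN^{O(1)}}$. The implied constants never depend on $c$. For small $c$, both $K$ and $\beta/\log\Lambda$ exceed any prescribed power of $N$. So we may assume that all factors of the following two kinds that occur below satisfy

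$$\Upsilon\le\rho^{-K/N^3},\qquad \Lambda^{N^{O(1)}}\le\rho^{-1/N^{13}}. \tag{1}$$

**Layers.** A *key* is a standard Gaussian matrix $A\in\mathbb R^{k\times K}$ conditioned on $\|A\|\le\Lambda$. The conditioning at most doubles probabilities. A *layer of scale* $s\in\{1,\rho\}$ maps a *plaintext* $z\in\mathbb R^k$ to the *ciphertext* $(g,Ag+sz)$. The *seed* $g\sim\mathcal N(0,I_K)$ is fresh for each sample.

From the outside in, the instance consists of:

- $N-1$ *levels*, each made of four layers with scales $\rho,1,1,\rho$;
- a *final* layer of scale $\rho$;
- a *core* layer of scale $\rho$, whose plaintext is a scalar $\nu\sim\mathcal N(0,1)$.

The keys are independent. The outermost ciphertext $\bar x$ has dimension $(4N-2)K+1\le d$. We pad it with zeros when forming examples.

Write $\bar x=\mathsf T(\text{seeds},\nu)$. The inverse of one layer has operator norm at most $3\Lambda/s$, so $\|\mathsf T^{-1}\|_{\rm op}\le\rho^{-3N}$. For the same reason, every intermediate ciphertext is a centered Gaussian whose covariance satisfies

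$$\Sigma\succeq\rho^{6N}I,\qquad\operatorname{tr}\Sigma\le\Lambda^3. \tag{2}$$

**Labels.** Draw $y$ uniformly and replace $\nu$ by $\nu+y\rho^{-1/2}$. This adds $y\rho^{2N-1/2}$ to the last coordinate of $\bar x$, whatever the keys are. Divide the result by $\Lambda^3$ and round toward zero to obtain $x$. Let $\mathcal D$ be the law of $(x,y)$ conditioned on $\|\bar x\|\le\Lambda^3/2$ and $|\nu|\le\Lambda$. These conditions fail with probability at most $\eta$.

Let $\theta^*$ be the row of $\mathsf T^{-1}$ that recovers $\nu$. Then $\|\theta^*\|\le\rho^{-3N}\le\lambda^{-1/4}$, and

$$y\,\theta^{*T}x\ge\Lambda^{-3}(\rho^{-1/2}-\Lambda)-\|\theta^*\|\sqrt d\,2^{-w}\ge1 .$$

This proves part 1 of Theorem 1.1.

**The covariance oracle.** For a source $\mathcal N(0,\Sigma)$, put $\|u\|_\Sigma=\|\Sigma^{1/2}u\|$. A vector $e$ is an *$\epsilon$-estimate* of $\Sigma u$ if

$$\|\Sigma^{-1/2}(e-\Sigma u)\|\le\epsilon\|u\|_\Sigma .$$

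A *call* to the oracle $\mathsf O_\epsilon$ at $u$ returns $\Sigma u+\epsilon\|u\|_\Sigma\,z$, where $z$ is a fresh sample. For a matrix $M$, a *left query* $u$ returns $u^TM$, and a *right query* $v$ returns $Mv$.

The next lemma is routine and is proved in Appendix A.

**Lemma 2.1 (Working with Estimates).** *Let $\epsilon\le1$ and $q,t\le N^{O(1)}$.*

*(a) A call to $\mathsf O_\epsilon$ is a $\Lambda\epsilon$-estimate, except with probability $e^{-\Lambda}$. Conversely, an $(\epsilon/\Lambda^3)$-estimate and one sample simulate a call to $\mathsf O_\epsilon$ within total variation distance $\Lambda^{-2}$.*

*(b) Let $\dim U=q$. With $q$ samples and $q$ calls to $\mathsf O_\epsilon$, one obtains a linear map on $U$ that is a $\Lambda^5\epsilon$-estimate of $\Sigma u$ at every $u\in U$, except with probability $\Lambda^{-2}$.*

*(c) Let $\epsilon\le\Lambda^{-10}$. Any $q$ adaptive left and right queries to a matrix of $t$ independent samples can be simulated within distance $\eta$, using $O(q^2)$ samples and calls to $\mathsf O_\epsilon$.*

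Estimates also pass through layers. Suppose the ciphertext is $\mathsf T(g,z)$, where $g$ is standard Gaussian and $z\sim\mathcal N(0,\Sigma)$. Let $\Sigma^+$ be its covariance, and write $\mathsf T^Tu=(u_g,u_z)$. Then

$$\Sigma^+u=\mathsf T(u_g,\Sigma u_z),\qquad\|u\|_{\Sigma^+}^2=\|u_g\|^2+\|u_z\|_\Sigma^2 . \tag{3}$$

Substituting an $\epsilon$-estimate for $\Sigma u_z$ therefore gives an $\epsilon$-estimate of $\Sigma^+u$.

**Agents.** An *agent* draws samples from a source and calls its oracle. It also takes part in at most $N$ exchanges of $S$-bit messages with an *environment*. The environment may depend on all the keys. It sees only the messages, and not the agent's samples or coins.

One agent *simulates* another *with error* $\delta$ if

$$\mathbb E_{\rm keys}\ \max_{\rm environments}\ d_{TV}(\text{the two transcripts})\le\delta .$$

It suffices to consider deterministic environments. Errors add when simulations are composed. In the next two sections, the agent being simulated does not depend on the keys of the layers in question, and all other keys are fixed.

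## 3 Reducing the Number of Oracle Calls

**Lemma 3.1 (Few Calls Get Through a Layer).** *Suppose an agent uses $t\le N^{72}$ samples and $t$ calls to $\mathsf O_\epsilon$ on the ciphertext of a layer of scale $\rho$, where $\Lambda^{-20N}\le\epsilon\le1$. Let $r=4N^5$. The agent can be simulated with error $O(\eta)$ by one that knows the key and uses $2t+r^2$ samples and $r^2$ calls to $\mathsf O_{\epsilon/\Lambda^{10}}$ on the plaintext.*

*If the agent receives no messages, we may take $r=0$, and its output may be of any length.*

*Proof.* Ciphertext samples are made from plaintext samples. For a call at $u=(u_1,u_2)$, the vectors in (3) are $u_g=u_1+A^Tu_2$ and $u_z=\rho u_2$.

The simulator keeps a subspace $U$, initially zero. A call is a *hit* if

$$\|u_g\|<\rho^{1/2}\|\Pi_{U^\perp}u_2\| .$$

On a hit, the simulator adds $u_2$ to $U$ and recomputes the linear estimate on $U$ by Lemma 2.1(b). It gives up at hit number $r+1$.

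After this update, we always have $\|\Pi_{U^\perp}u_z\|\le\rho^{1/2}\|u_g\|$. In (3), replace $\Sigma u_z$ by the stored estimate of $\Sigma\,\Pi_Uu_z$. By (2), the result estimates $\Sigma^+u$ with accuracy

$$\epsilon\Lambda^{-5}+2\Lambda^2\rho^{1/2}\le\epsilon\Lambda^{-3}.$$

Lemma 2.1(a) turns this estimate into an answer. It remains to bound the probability of more than $r$ hits in the real execution.

For any environment, this probability is at most a sum over the $2^{NS}$ fixed sequences of incoming messages. Fix one sequence, and normalize each call so that $\|u\|=1$.

Replace each oracle answer by $\sigma z$, where $z$ is a fresh ciphertext sample and $\sigma$ is a uniformly random power of two in $[\rho^{3N},\Lambda^2]$. One of these $O(N\beta)$ values lies in $[2\|u\|_{\Sigma^+},4\|u\|_{\Sigma^+}]$. For that value, the density of the true answer is at most $2(4/\epsilon)^{d}$ times the density of $\sigma z$. So the replacement lowers the probability of any event by at most a slack factor.

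The calls are now functions of coins and $2t\le K/2$ ciphertext samples. Drop the conditioning on $\|A\|$. Condition on the coins, the plaintexts, the seed matrix $X$, and $AX$. This fixes all calls. The restriction of $A$ to the orthogonal complement of the seeds is still standard Gaussian.

Fix which calls are the first $r+1$ hits, in at most $2^t$ ways. Consider these calls in order, and project each $u_g$ orthogonally to the seeds. Given the earlier projections, the current one is a shifted Gaussian in at least $K/2$ dimensions, with standard deviation $\|\Pi_{U^\perp}u_2\|$ in each. The hit condition therefore has conditional probability at most $\rho^{K/4}$.

The total probability is $\lesssim2^{NS}\rho^{(r+1)K/4}=\rho^{K/4}$, which is less than $\eta$ by (1). Without incoming messages, the factor $2^{NS}$ is absent and $r=0$ suffices. ∎

## 4 Reducing the Number of Samples

Consider three layers with keys $A_1,A_2,A_3$ and scales $1,1,\rho$, listed from the outside in. Alice holds a matrix $C$ of $t\le N^{72}$ ciphertexts, whose plaintexts form the matrix $M$. She runs a protocol of $p\le N^{11}$ rounds with an environment. In each round she receives $S$ bits and sends $S$ bits.

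**Lemma 4.1 (Lifting).** *There is a simulator that knows the three keys and makes $O(p^3N^5)$ left and right queries to $M$. For every fixed $M$ with $\|M\|\le\Lambda^3$, it simulates Alice with error $O(\eta)$.*

The number of queries does not depend on $t$. This is what allows the recursion to close.

### 4.1 Preliminaries

In this section, matrices of data have $t$ columns and $D\le4NK$ rows. For a $t\times t$ matrix $P\succeq I$, put $\|C\|_P=\|CP^{1/2}\|$. A *$P$-block* is a set of $P$-diameter $\Lambda^{O(1)}$. We use three elementary facts:

- A $P$-block has volume $\lesssim\det(P)^{-D/2}$.
- A $P$-block is covered by $\lesssim1$ sets of $P$-diameter $1$.
- An $I$-block is covered by $\lesssim\det(P)^{D/2}$ sets of $P$-diameter $1$.

We also need a discrete family of such matrices, constructed in Appendix B.

**Lemma 4.2 (Shapes).** *There is a countable set $\mathcal P\ni I$ of matrices $P\succeq I$ such that $\sum_{P\in\mathcal P}\det(P)^{-t}\lesssim1$. For every $P'\succeq I$, some $P\in\mathcal P$ satisfies $P'\preceq P\preceq4P'$.*

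For $f\ge0$ on $\mathbb R^{D\times t}$ with $D=K+k$, define

$$f^A(Z)=\mathbb E_X\,f(X,AX+Z),$$

where $X$ is a standard Gaussian $K\times t$ matrix. Then $\int f^A\le\int f$. If $f$ is supported on a $P$-block, then so is $f^A$. If moreover $f\le a$, then $f^A\lesssim a\det(P)^{-K/2}$.

Finally, let $m=\lfloor K/8\rfloor$, and define the central difference

$$\Delta_Ef(Z)=\sum_{j=-m}^m(-1)^j\binom{2m}{m+j}f(Z+jE).$$

Below, $\ell$ is any integer with $1\le\ell\le N^{30}$.

### 4.2 Lemmas

**Lemma 4.3 (Spread Functions Become Bounded).** *Let $f\ge0$ be supported on a $P_0$-block. Suppose that for every $P\succeq P_0$ and every set $Q$ of $P$-diameter at most $1$,*

$$\int_Qf\lesssim a\,\det(P)^{-D/2}\left(\frac{\det P}{\det P_0}\right)^{K/8}. \tag{4}$$

*Then, for each fixed $Z$, we have $f^A(Z)\lesssim a\det(P_0)^{-K/2}$ except with probability $\rho^{\ell K}$.*

*Proof.* Change variables by $C\mapsto CP_0^{1/2}$, and bound the density of $X$ by $1$. We may then assume $P_0=I$ and $a=1$, and must bound

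$$J(A)=\int f(X,AX+Z)\,dX .$$

Take $A$ to be an unconditioned Gaussian, and insert the indicator of $\|A\|\le\Lambda$. Let $X_0$ be the $X$-part of some point of the support. Condition on $AX_0$, translate $X$ by $X_0$, and absorb $AX_0$ into $Z$. Now $\|X\|\le\Lambda^{O(1)}$ on the support.

Let $j=\lfloor K/4t\rfloor-1$. Expand $J(A)^j$ as an integral over $X_1,\dots,X_j$, and integrate out one factor at a time, starting with the last.

At step $i$, let $\Pi$ be the projection orthogonal to the columns of $X_0,\dots,X_{i-1}$. Its kernel has dimension at most $K/4$. Condition on $\bar A=A(I-\Pi)$, which has norm at most $\Lambda$. For $X=X_i$, put $\Gamma=X^T\Pi X$. Then $AX=\bar AX+B\Gamma^{1/2}$, where $B$ is standard Gaussian, and $\|A\|\le\Lambda$ implies $\|B\|\le\Lambda$. So the factor contributes at most

$$\iint f(X,Y)\,\det(\Gamma)^{-k/2}\,\mathbf 1\!\left[\|(Y-\bar AX-Z)\Gamma^{-1/2}\|\le\Lambda\right]dX\,dY. \tag{5}$$

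Split the domain according to a shape $P$ with $I+\Gamma^{-1}\preceq P\preceq4(I+\Gamma^{-1})$. On the part with shape $P$, we have $\det(\Gamma)^{-1}\le\det P$. Also, both $\|\Pi X\|_P$ and $\|Y-\bar AX-Z\|_P$ are at most $\Lambda^{O(1)}$.

The possible values of $(I-\Pi)X$ are covered by $\lesssim\det(P)^{K/8}$ sets of $P$-diameter $1$. Once such a set is fixed, $(X,Y)$ lies in a $P$-block. By (4), the integral (5) is therefore

$$\lesssim\sum_{P\in\mathcal P}\det(P)^{\frac k2+\frac K8-\frac D2+\frac K8}=\sum_{P\in\mathcal P}\det(P)^{-K/4}\lesssim1 .$$

Thus $\mathbb E\,J(A)^j\le\Upsilon^j$ for a slack factor $\Upsilon$. By Markov's inequality, $J(A)\le\Upsilon\rho^{-\ell K/j}$ except with probability $\rho^{\ell K}$. Since $K/j\le8t$, this threshold is a slack factor. ∎

**Lemma 4.4 (Small Functions Stay Small).** *Let $0\le f\lesssim a$ be supported on a $P_0$-block, with $\int f\le\rho^{K/100}a\det(P_0)^{-D/2}$. Then, for each fixed $Z$,*

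$$f^A(Z)\le\rho^{K/N^2}a\det(P_0)^{-K/2}$$

*except with probability $\rho^{\ell K}$.*

*Proof.* If $Q$ has $P$-diameter at most $1$, then

$$\int_Qf\lesssim a\min\{\det(P)^{-D/2},\ \rho^{K/100}\det(P_0)^{-D/2}\}.$$

Bound the minimum by a geometric mean that gives the second term weight $K/4D\ge1/16N$. This yields (4) with $a\rho^{K/1600N}$ in place of $a$. Now apply Lemma 4.3 and (1). ∎

**Lemma 4.5 (A Large Set of Keys Pins Few Directions).** *Let $\mathcal K\subset\mathbb R^{k\times K}$ have Gaussian measure at least $\rho^{\ell K/10}$. There are a probability measure $\tau$ on $\mathcal K$ and a $k\times k$ matrix $G\succeq I$ with $\det G\le\rho^{-\ell/2}$ such that, for all $\Xi$ and $B$,*

$$\mathbb E_{A\sim\tau}\,e^{-\|\Xi+A^TB\|^2/2}\le2\left(1+\|G^{-1/2}B\|^2\right)^{-K/4}.$$

*Proof.* For $\Xi,B$ with any common number of columns, let $\psi_{\Xi,B}(A)=e^{-\|\Xi+A^TB\|^2/2}$. A Gaussian integral gives $\mathbb E\,\psi_{\Xi,B}\le\det(I+BB^T)^{-K/2}$. Hence

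$$\Phi(\Xi,B):=\det(I+BB^T)^{K/4}\,\mathbb E[\mathbf 1_{\mathcal K}\psi_{\Xi,B}]\le\det(I+BB^T)^{-K/4}.$$

Choose $(\Xi_*,B_*)$ at which $\Phi$ is at least half of its supremum. Let $G=I+B_*B_*^T$. Since $\Phi(0,0)\ge\rho^{\ell K/10}$, we get $\det G\le\rho^{-\ell/2}$.

Let $\tau$ be the Gaussian measure reweighted by $\mathbf 1_{\mathcal K}\psi_{\Xi_*,B_*}$. Appending $(\Xi,B)$ to $(\Xi_*,B_*)$ at most doubles $\Phi$. Therefore

$$\mathbb E_\tau\psi_{\Xi,B}\le2\left(\frac{\det(G+BB^T)}{\det G}\right)^{-K/4}=2\det(I+B^TG^{-1}B)^{-K/4}.$$

The last determinant is at least $1+\|G^{-1/2}B\|^2$. ∎

By continuity, $(\Xi_*,B_*)$ may be taken rational. So all choices below can be made measurably in the keys.

**Lemma 4.6 (Bounded Functions Become Smooth).** *Let $f_u$ be finitely many functions with $0\le f_u\lesssim a_u$, each supported on a $P$-block for the same $P$. Put $\mu_u=a_u\det(P)^{-D/2}$. Except with probability $2\rho^{\ell K/10}$ over $A$, there are a subspace $U\subset\mathbb R^k$ of dimension at most $\ell$ and numbers $\gamma_u\ge0$ such that $\sum\gamma_u\mu_u\lesssim\sum\mu_u$ and*

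$$\int|\Delta_Ef_u^A|\le\gamma_u\mu_u\left(\rho^{-1/4}\|E\|_P\right)^{2m}\qquad\text{whenever }\Pi_UE=0. \tag{6}$$

*Proof.* First let $0\le f\le1$ be supported on a unit cube, and put $f_A(Z)=\int f(X,AX+Z)\,dX$. The Fourier transform of $f_A$ at $B$ is $\hat f(-A^TB,B)$. Its support has volume $\lesssim1$ when $\|A\|\le\Lambda$.

The multiplier of $\Delta_E$ has absolute value at most $|\langle B,E\rangle|^{2m}$. For any $G\succeq I$, Cauchy–Schwarz and Plancherel therefore give

$$\gamma(A)^2:=\sup_E\frac{\left(\int|\Delta_Ef_A|\right)^2}{\|G^{1/2}E\|^{4m}}\lesssim\int\|G^{-1/2}B\|^{4m}\,|\hat f(-A^TB,B)|^2\,dB .$$

Write $f=\tilde f\,e^{-\|X-X_0\|^2/2}$, where $X_0$ is the $X$-part of the center of the cube. Then $\int\tilde f^2\lesssim1$. Up to phases, $\hat f$ is a Gaussian average of $\hat{\tilde f}$ in the first variable. By Jensen's inequality,

$$|\hat f(-A^TB,B)|^2\le\int|\hat{\tilde f}(\Xi,B)|^2\,e^{-\|\Xi+A^TB\|^2/2}\,d\Xi .$$

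Suppose $(\tau,G)$ comes from Lemma 4.5, applied to a set of keys of norm at most $\Lambda$. Since $2m\le K/4$, the last two displays give $\mathbb E_\tau\gamma(A)^2\lesssim\int\tilde f^2\lesssim1$.

Now multiply each $f_u$ by the density of $X$, change variables by $C\mapsto CP^{1/2}$, and cut the support into $\lesssim1$ unit cubes. It follows that

$$\gamma_u(A,G):=\sup_E\frac{\int|\Delta_Ef_u^A|}{\mu_u\|G^{1/2}E\|_P^{2m}}$$

satisfies $\mathbb E_\tau\gamma_u\le\Upsilon$, for one slack factor $\Upsilon$ that does not depend on $\tau$.

Let $\mathcal K$ be the set of keys for which no $G\succeq I$ with $\det G\le\rho^{-\ell/2}$ achieves $\sum\gamma_u\mu_u\le\Upsilon\sum\mu_u$. If $\mathcal K$ had Gaussian measure at least $\rho^{\ell K/10}$, averaging over its measure $\tau$ would give a contradiction.

For a key outside $\mathcal K$, take such a $G$. Let $U$ be spanned by its eigenvectors with eigenvalue above $\rho^{-1/2}$. Then $\dim U\le\ell$, and (6) follows. ∎

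### 4.3 Proof of the Lifting Lemma

Let $D$ be the number of rows of $C$.

**Step 1: refining the protocol.** A *cell* of shape $P\in\mathcal P$ is a set of the form

$$\{C:\ CP^{1/2}\in\Lambda^5(H+[-\tfrac12,\tfrac12)^{D\times t})\},$$

where $H$ is an integer matrix. The *score* of such a cell $Q$ for a function $f$ is $\det(P)^{-K/8}\operatorname{avg}_Qf$.

We build a tree that does not depend on the three keys. Each node $v$ has the following data:

- a function $f_v(C)\in[0,1]$, the probability that Alice follows the path to $v$ when given the incoming messages on that path;
- a cell $Q_v$ of shape $P_v$ that contains the support of $f_v$;
- a *height* $a_v\le1$ and a *mass* $\mu_v=a_v\det(P_v)^{-D/2}$.

At the root, the cell is the one of shape $I$ around the origin, the function is its indicator, and the height is $1$. An incoming message changes none of the data.

Suppose Alice is about to speak at $v$. Let $f_{v,o}$ be the part of $f_v$ on which she sends $o$. Discard $o$ if $\operatorname{avg}_{Q_v}f_{v,o}\le\rho^K2^{-S}a_v$. For each remaining $o$ and each $C\in Q_v$, let $Q(o,C)$ be the cell containing $C$ that has the largest score for $f_{v,o}$. Break ties in a fixed order. The maximum exists because only finitely many shapes have determinant below any given bound.

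Alice now makes two announcements.

1. She announces the shape of $Q(o,C)$. The new node inherits $Q_v$ and $a_v$.
2. She announces $o$ and $Q=Q(o,C)$. The new node $u$ has $f_u=f_{v,o}\mathbf 1[Q(o,C)=Q]$, cell $Q$, and height $\operatorname{avg}_Qf_{v,o}$.

The environment sees only $o$. We omit nodes whose function is zero. A node at which Alice is about to make an announcement is a *speaking node*. A path contains at most $2p$ of them. All children of a speaking node have cells of the same shape.

The tree has three properties.

*(i) Each $f_v$ satisfies (4) with $a=a_v$ and $P_0=P_v$. Also $\int f_v\lesssim\mu_v$.*

It suffices to check a node $u$ created by a second announcement. A set of $P$-diameter $1$ meets $\lesssim1$ cells of a shape between $P$ and $4P$. Any such cell that meets the support of $f_u$ has score at most that of $Q_u$. This gives (4).

*(ii) We have $\det P_v\le\rho^{-9pN^4}$. Only $\lesssim1$ shapes occur. The tree has at most $\rho^{-\ell K/20}$ nodes, for some $\ell=O(p^2N^5)$.*

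The cell $Q_v$ is always a candidate for $Q(o,C)$. So $a_v\det(P_v)^{-K/8}$ drops by a factor of at most $\rho^{-K}2^S$ per round. It starts at $1$, and $a_v\le1$, which gives the determinant bound. Lemma 4.2 then bounds the number of shapes. At most $\lesssim\det(P)^{D/2}$ cells of shape $P$ meet the root cell, which bounds the number of nodes. We use this $\ell$ from now on.

*(iii) The children of a speaking node $v$ have total mass $\lesssim\mu_v$. The discarded part of $f_v$ has integral $\lesssim\rho^K\mu_v$.*

For a first announcement, the mass bound follows from (ii). For a second announcement, the cells of one shape are disjoint and the functions $f_{v,o}$ sum to at most $f_v$. The discarded part comes from at most $2^S$ messages.

**Step 2: applying the keys.** Call an input $C'$ of the first layer *good* if

$$f_v^{A_1}(C')\le\Upsilon a_v\det(P_v)^{-K/2}\quad\text{for every node }v,$$

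where $\Upsilon$ is the slack factor from Lemma 4.3. By (i), (ii) and a union bound, each fixed $C'$ is good except with probability $\eta$ over $A_1$. Define

$$f_v'=f_v^{A_1}\mathbf 1_{\rm good},\qquad f_v''=(f'_v)^{A_2},\qquad\pi_v(M)=(f''_v)^{A_3}(\rho M).$$

Thus $\pi_v(M)$ is the probability that Alice follows the path to $v$ and $C'$ is good. The actual $C'$ is independent of $A_1$, and $C$ lies in the root cell except with probability $\eta$. Hence $\mathbb E[1-\pi_{\rm root}(M)]\le2\eta$.

Both $f'_v$ and $f''_v$ are supported on $P_v$-blocks, and

$$f'_v\lesssim a_v\det(P_v)^{-K/2},\qquad f''_v\lesssim a_v\det(P_v)^{-K}. \tag{7}$$

For each speaking node $v$, apply Lemma 4.6 with key $A_2$ to the functions $f'_u$ of its children. Except with probability $\eta$, this succeeds at every $v$. It gives subspaces $U_v$ and numbers $\gamma_u$.

Call a child *smooth* if $\gamma_u\le\rho^{-K/50}$. By (iii), the other children have total mass $\lesssim\rho^{K/50}\mu_v$. Together with the bound on the discarded part, this gives

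$$\int\Big(f''_v-\sum_{u\text{ smooth}}f''_u\Big)\le\rho^{K/100}\mu_v . \tag{8}$$

**Step 3: the simulator.** A change $E$ in $M$ changes the argument of $f''_u$ by $(0;\rho E)$, where the zero block occupies the seed rows.

At a speaking node $v$, let $V_v$ be spanned by the eigenvectors of the children's common shape with eigenvalue above $\rho^{-1/2}$. By (ii), $\dim V_v\le18pN^4$. Let $\mathcal W_v$ be the space of matrices $E$ such that

$$\Pi_{U_{v'}}(0;E)=0\quad\text{and}\quad E\,\Pi_{V_{v'}}=0$$

for $v'=v$ and for every speaking ancestor $v'$ of $v$.

On reaching $v$, the simulator makes at most $\ell$ left queries and $18pN^4$ right queries. It then knows the orthogonal projection $M_v$ of $M$ onto $\mathcal W_v^\perp$. It moves to a smooth child $u$ with probability proportional to $\pi_u(M_v)$. If these numbers all vanish, it continues arbitrarily. The total number of queries is $O(p^3N^5)$.

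**Step 4: the error terms.** For the $i$-th speaking node $v$ on a path, put $\sigma_i=\rho^{-1/4+i/(16p)}$. Let $\zeta_v\in\mathcal W_v$ have density proportional to $e^{-\|\zeta\|/\sigma_i}$. Then $\|\zeta_v\|/\sigma_i$ has a Gamma distribution with parameter $\dim\mathcal W_v$. In particular, $\|\zeta_v\|\le\Lambda\sigma_i$ except with probability $e^{-\Lambda/3}$.

For a smooth child $u$ of $v$, define

$$R_u(M')=\mathbb E\,|\Delta_{\zeta_v}\pi_u(M')|,\qquad L_v=\pi_v(M)-\sum_{u\text{ smooth}}\pi_u(M).$$

Call a node $v$ *near* if $Q_v$ is within $P_v$-distance $1$ of some ciphertext matrix with plaintext $M$. Its *weight* is

$$\omega_v=a_v\det(P_v)^{-3K/2}\,\mathbf 1[v\text{ is near}].$$

We claim that, except with probability $\eta$ over $A_3$,

$$L_v\le\rho^{K/N^2}\omega_v,\qquad\mathbb E\,R_u(M+\xi)\le\rho^{K/N^2}\omega_u+e^{-\Lambda/4} \tag{9}$$

for all speaking nodes $v$, all smooth children $u$, and all of the following shifts $\xi$:

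- $\xi=0$;
- $\xi=M_v-M$;
- $\xi=j\zeta_{v^+}$, where $1\le j\le m$ and $v^+$ is a speaking node that can come next on a path through $u$ (possibly $u$ itself).

These shifts lie in $\mathcal W_v$, and their laws do not depend on $A_3$.

The bound on $L_v$ follows from (7), (8) and Lemma 4.4, because $L_v=0$ unless $v$ is near.

For the second bound, let $\mathcal E$ be the event that $\|\zeta_v\|\le\Lambda\rho^{-1/4}$ and $\|\xi\|\le m\Lambda\rho^{-1/4}$. Since $\pi_u\le1$, its complement contributes at most $e^{-\Lambda/4}$. The remaining contribution is at most $\phi^{A_3}(\rho M)$, where

$$\phi(Z)=\mathbb E\Big[\mathbf 1_{\mathcal E}\,\big|\Delta_{(0;\rho\zeta_v)}f''_u\big(Z+(0;\rho\xi)\big)\big|\Big].$$

Every $E\in\mathcal W_v$ satisfies $\|\rho E\|_{P_u}\le\rho^{3/4}\|E\|$. So on $\mathcal E$, all displacements in this formula have $P_u$-norm at most $1$. It follows that $\phi$ is supported on a $P_u$-block, and that $\phi^{A_3}(\rho M)=0$ unless $u$ is near. By (7) and (6),

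$$\phi\lesssim a_u\det(P_u)^{-K},\qquad\int\phi\le\rho^{-K/50}(\Lambda\rho^{1/4})^{2m}\mu_u\le\rho^{K/100}\mu_u .$$

Lemma 4.4 now applies. A union bound over nodes and shifts proves (9).

The event (9) concerns the whole tree. We may therefore fix the keys and then choose any deterministic environment. Call a node *reachable* if its path agrees with that environment and uses only smooth children. We claim that

$$\sum_{v\text{ reachable}}\omega_v\lesssim1 . \tag{10}$$

Fix a round. The functions $f_{v,o}$ of the reachable nodes in that round sum to at most $1$. So, among the nodes created by its second announcement, those with a given cell have heights summing to at most $1$.

Next, ciphertexts with plaintext $M$ are an affine function of the $3K\times t$ matrix of seeds. Its linear part is left multiplication by a matrix of norm $\Lambda^{O(1)}$. For ciphertexts of norm $\Lambda^{O(1)}$, the seeds lie in an $I$-block. Hence $\lesssim\det(P)^{3K/2}$ near cells of shape $P$ meet the root cell.

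Sum over shapes and rounds. Every other node inherits its cell and height from one of these nodes or from the root, and each of those has $\lesssim1$ reachable heirs. This proves (10).

By (1), (ii) and (10), the right-hand sides of (9) sum to at most $\eta$ over the reachable nodes.

**Step 5: summing the errors.** For a function $\pi\ge0$, put

$$T_v\pi(M')=2\sum_{j=1}^m\mathbb E\,\pi(M'+j\zeta_v).$$

Solve the definition of $\Delta_{\zeta_v}\pi_u$ for its middle term and take expectations. Since $\zeta_v$ is symmetric, this gives

$$\Big|\pi_u(M')-\sum_{j=1}^mc_j\,\mathbb E\,\pi_u(M'+j\zeta_v)\Big|\le R_u(M'),\qquad|c_j|\le2 .$$

A shift by $E\in\mathcal W_v$ changes the density of $j\zeta_v$ by a factor of at most $e^{\|E\|/\sigma_i}$. Therefore

$$|\pi_u(M+E)-\pi_u(M)|\le(e^{\|E\|/\sigma_i}-1)\,T_v\pi_u(M)+R_u(M)+R_u(M+E), \tag{11}$$

$$\pi_u(M+E)\le e^{\|E\|/\sigma_i}\,T_v\pi_u(M)+R_u(M+E). \tag{12}$$

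Let $\Psi_i$ be the sum of $T_v\pi_v(M)$ over the reachable nodes $v$ that are the $i$-th speaking node on their path. Then $\Psi_1\le2m$.

Suppose $v^+$ is the next speaking node after the child $u$ of $v$, so that $\pi_{v^+}=\pi_u$. By (1), for $j\le m$,

$$\mathbb E\,e^{j\|\zeta_{v^+}\|/\sigma_i}=(1-j\rho^{1/(16p)})^{-\dim\mathcal W_{v^+}}\le2 .$$

Apply (12) with $E=j\zeta_{v^+}$, sum over $j$ and $u$, and use $\sum_u\pi_u\le\pi_v$. We obtain $\Psi_{i+1}\le4m\Psi_i+2m\eta$. Hence $\Psi_i\le(6m)^i$.

Now couple the simulator with the real process, one announcement at a time. For nonnegative vectors $x\neq0$ and $x'\neq0$,

$$\|x\|_1\left\|\frac{x}{\|x\|_1}-\frac{x'}{\|x'\|_1}\right\|_1\le2\|x-x'\|_1 .$$

So the distance between the transcripts is at most

$$1-\pi_{\rm root}(M)+\sum_{\substack{v\text{ reachable,}\\ \text{speaking}}}\Big(L_v+2\sum_{u\text{ smooth}}|\pi_u(M)-\pi_u(M_v)|\Big).$$

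We have $\|M-M_v\|\le\Lambda^3$ and $\sigma_i\ge\rho^{-1/8}$. By (9) and (11), the sum over $v$ is at most

$$O(\eta)+O\big(\Lambda^3\rho^{1/8}\,p\,(6m)^{2p}\big)=O(\eta).$$

This bound holds for all environments at once. Averaging over the keys proves Lemma 4.1. ∎

## 5 Proofs of Main Results

*Proof of Theorem 1.2.* Fix the shared coins of the protocol. Drop the conditioning in the definition of $\mathcal D$, at a cost of $O(2^N\eta)$ in total variation. A leaf can then make its labelled example from one sample $\bar x$, without knowing any key.

We prove the following statement by induction on $j=0,\dots,N-1$.

> Every subtree of height $j$ is simulated, with error $O((2^j-1)\eta)$, by an agent that knows only the keys of the outer $j$ levels. The agent uses at most $N^{71}$ samples and $N^{71}$ calls to $\mathsf O_{\Lambda^{-20j}}$ on the source beneath those levels.

A leaf is such an agent for $j=0$.

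For the induction step, take a node of height $j+1$ and replace both of its subtrees by their simulators. Together with the node, they form one agent with $2N^{71}$ samples and calls. Its environment is the node's parent.

Apply Lemma 3.1 to the first layer of level $j+1$. The new agent makes $r^2=O(N^{10})$ calls, with accuracy $\epsilon=\Lambda^{-20j-10}$. It uses at most $N^{72}-r^2$ samples. Its source is the ciphertext of the remaining three layers of that level.

We next turn its calls into finite messages. Split the agent into Alice, who holds the samples, and a server, who knows the three keys. To make a call, Alice normalizes $u$, rounds it to multiples of $\rho^{7N}$, and sends it to the server. The server calls $\mathsf O_{\epsilon/\Lambda^{10}}$ on the plaintext, applies (3), and returns the rounded result.

By (2) and Lemma 2.1(a), Alice receives an $(\epsilon/\Lambda^3)$-estimate, except with negligible probability. With one more sample, she turns it into a simulated answer. Outside the same negligible event, these messages have $O(N^2K\beta)\le S$ bits.

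Alice now runs a protocol of $p=O(N^{10})$ rounds. Her environment consists of the parent and the server. It is independent of her plaintext matrix $M$, which satisfies $\|M\|\le\Lambda^3$ except with probability $\eta$.

Lemma 4.1 replaces Alice by $O(N^{35})$ left and right queries to $M$. Lemma 2.1(c) replaces these queries by $O(N^{70})$ samples and calls to $\mathsf O_{\epsilon/\Lambda^{10}}$. Including the server, both counts are at most $N^{71}$. The step adds $O(\eta)$ to the errors of the two subtrees, which completes the induction.

At the root, replace both subtrees by their simulators. The resulting agent receives no messages. So Lemma 3.1 applies to the final layer with $r=0$. We conclude that, jointly with the keys and within distance $O(2^N\eta)$, the predictor $h$ can be produced from coins, the keys other than the core key, and at most $N^{72}$ samples

$$(g,\ a^Tg+\rho\nu).$$

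Here $a\in\mathbb R^K$ is the core key. At a further cost of $\eta$, take $a$ to be an unconditioned Gaussian.

Let $(x_1,y_1)$ and $(x_2,y_2)$ be fresh examples. Then

$$\mathbb E\,\mathrm{adv}(h)^2=\mathbb E[y_1h(x_1)\,y_2h(x_2)].$$

Condition on the coins, the other keys, $y_1$, and all seeds and values $\nu$, including those of the two fresh examples. Also condition on $a^Tg$ for the training samples and for the first fresh example. This determines $h$ and $y_1h(x_1)$.

The point $x_2$ is now a function of $a^Tg_2+y_2\sqrt\rho$, where $g_2$ is its core seed. The variable $a^Tg_2$ is Gaussian. Its standard deviation $\sigma$ is the distance from $g_2$ to the span of the earlier core seeds. That span has codimension at least $3$, so $\mathbb E[1/\sigma]\le1$.

The laws of $x_2$ for the two labels are at distance at most $\sqrt\rho/\sigma$. Hence

$$\mathbb E\,\mathrm{adv}(h)^2\le\sqrt\rho+O(2^N\eta)\le2^{-3N}.$$

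Markov's inequality completes the proof. ∎

*Proof of Theorem 1.1.* Part 1 was proved in Section 2. For part 2, place the stream on the leaves in order, and ignore any unused leaves. In each pass, a node receives the memory state, passes it through its left and right subtrees, and returns it. This is a tree protocol with $N$ exchanges per edge, so Theorem 1.2 applies.

For the last claim, let $h$ be $\hat\theta^Tx+\hat b$ clipped to $[-1,1]$. The hinge loss at $(x,y)$ is at least $1-y\,h(x)$. So $F_\lambda(\hat\theta,\hat b)\ge1-\mathrm{adv}(h)$. ∎

*Proof of Corollary 1.3.* Draw the $n$ examples independently from $\mathcal D$. Their order is then uniformly random, and the optimum is at most $\sqrt\lambda$.

Given its coins, the algorithm has at most $2^{Ndw}$ possible outputs. By Hoeffding's inequality, none of the corresponding clipped predictors has empirical advantage above $\mathrm{adv}(h)+1/4$, except with probability $2^{Ndw}e^{-n/32}\le2^{-N}$. By Theorem 1.1, the empirical objective of the output is then at least $3/4-2^{-N}\ge1/2$, except with a further probability $2^{-N}$. ∎

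## A Proof of Lemma 2.1

The procedures below are invariant under linear changes of coordinates. So we take $\Sigma=I$ when bounding errors.

(a) The first claim is a Gaussian tail bound. For the second, let $e$ be an $\epsilon'$-estimate with $\epsilon'=\epsilon/\Lambda^3$, and let $z$ be a sample. Return $e+\epsilon\sqrt{u^Te}\,z$. Its mean is within $\epsilon'/\epsilon$ standard deviations of the correct mean. Its variance is correct up to a factor $1\pm\epsilon'$. So the distance is $O(\epsilon'/\epsilon+\epsilon'\sqrt d)\le\Lambda^{-2}$.

(b) Draw samples $z_1,\dots,z_q$, and take the basis $u_1,\dots,u_q$ of $U$ with $u_i^Tz_j=\delta_{ij}$. Call the oracle at each $u_i$ and extend linearly.

In orthonormal coordinates, this basis is the inverse of a standard Gaussian $q\times q$ matrix $H$. Considering the distance of each column to the span of the others gives $\Pr[\|H^{-1}\|_{\rm op}>x]\le q^{3/2}/x$. So the condition number is at most $\Lambda^3$, except with probability $\Lambda^{-2}/2$. By (a), the error at $u=\sum c_iu_i$ is then at most

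$$\Lambda\epsilon\sum|c_i|\,\|u_i\|\le\Lambda^5\epsilon\|u\|.$$

(c) Let the columns of $U$ be a basis for the left queries so far, and let $V$ be the span of the right queries. Given the answers, the vectors $Mv$, for $v$ in an orthonormal basis of $V^\perp$, are independent samples conditioned on the known values $\alpha=U^TMv$.

We may assume that a new right query is a unit vector $v\perp V$. Its answer is distributed as $z+J(\alpha-U^Tz)$, where $z$ is a fresh sample and $J=\Sigma U(U^T\Sigma U)^{-1}$. Use (b) to obtain an estimate $Y$ of $\Sigma U$, and replace $J$ by $Y(U^TY)^{-1}$.

Take $\Sigma=I$ and $U$ orthonormal. The replacement shifts the standard Gaussian component $\Pi_{U^\perp}z$ by an independent vector in $U^\perp$. This vector has norm $O(\Lambda^5\epsilon)\|\alpha-U^Tz\|$.

For a new left query $u\notin\operatorname{span}U$, only the answer on $V^\perp$ is unknown. Its conditional law is Gaussian and is determined by the quadratic form of $\Sigma$ on $\operatorname{span}(U,u)$. Use the form supplied by (b) instead. It is correct up to a factor $1\pm\Lambda^5\epsilon$. In orthonormal coordinates, each conditional mean changes by $O(\Lambda^5\epsilon)\|\alpha\|$, and each conditional variance changes by a factor $1\pm O(\Lambda^5\epsilon)$.

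Since $\mathbb E\|\Sigma^{-1/2}M\|\le\sqrt{dt}$, each query adds at most $\Lambda^7\epsilon+\Lambda^{-2}$ to the distance. Each uses $O(q)$ samples and calls. Summing over the $q$ queries proves (c). ∎

## B Proof of Lemma 4.2

Let $P'\succeq I$ have eigenvalues $\lambda_i\ge1$ and orthonormal eigenvectors $v_i$. Let $H'$ have columns $\sqrt{\lambda_i}\,v_i$, so that $P'=H'H'^T$. Round its entries to multiples of $1/4t$, obtaining $H$.

Then $\|H-H'\|_{\rm op}\le1/8$, while $\|H'^Tz\|\ge\|z\|$ for every $z$. So $P=2HH^T$ satisfies $P'\preceq P\preceq4P'$. Let $\mathcal P$ consist of $I$ and all matrices obtained in this way.

The columns $H_i$ satisfy $\det P\ge\prod_i\lambda_i\ge\prod_i\max\{1,\|H_i\|/2\}^2$. Therefore

$$\sum_{P\in\mathcal P}\det(P)^{-t}\le1+\Big(\sum_{z\in\frac1{4t}\mathbb Z^t}\max\{1,\|z\|/2\}^{-2t}\Big)^t\le O(t)^{t^2}\lesssim1 .$$

The inner sum is bounded by grouping the points $z$ into dyadic shells. ∎
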